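\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\title{A nearly exponential lower bound for the grid Ramsey problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEMMA}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CLAIM}[THM]{Claim}
\newtheorem{QUES}[THM]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\maketitle

\begin{abstract}
The grid Ramsey number $G(r)$ is the least $n$ such that every $r$-coloring of the edges of $K_n \times K_n$ contains a rectangle whose opposite sides have equal colors. Its finiteness is the first nontrivial case of the cube lemma that Shelah used to bound Hales--Jewett numbers, and his argument gives $G(r) \le 2^{O(r^2 \log r)}$. Conlon, Fox, Lee and Sudakov answered a question of Graham, Rothschild and Spencer by proving a quasipolynomial lower bound. We prove that $G(r) \ge 2^{r^{1-o(1)}}$. Equivalently, all such rectangles in $K_n \times K_n$ can be avoided with $(\log n)^{1+o(1)}$ colors.
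\end{abstract}

\section{Introduction}
\label{sec:intro}

The Hales--Jewett theorem \cite{HJ63} states that if the words of length $n$ over a fixed alphabet are colored with a fixed number of colors, and $n$ is large enough, then some combinatorial line is monochromatic. Much of Ramsey theory rests on it, and a good deal of work has gone into understanding how large $n$ has to be. The first primitive recursive bound was found by Shelah \cite{Shelah}. At the center of his proof is an iterated pigeonhole argument called the cube lemma. This paper concerns the two-dimensional case of that lemma, known as the grid Ramsey problem.

\subsection{The grid Ramsey problem}

The \emph{grid graph} $\Gamma_{n,n} = K_n \times K_n$ has vertex set $X \times Y$, where $X$ is a set of $n$ \emph{rows} and $Y$ is a disjoint set of $n$ \emph{columns}. It has two kinds of edges. The \emph{row edge} $(x;y,y')$ joins $(x,y)$ to $(x,y')$, and the \emph{column edge} $(x,x';y)$ joins $(x,y)$ to $(x',y)$. Two distinct rows and two distinct columns span a \emph{rectangle}, made of two row edges and two column edges. In an edge coloring, a rectangle is \emph{alternating} if its row edges have the same color as each other and so do its column edges. A coloring with no such rectangle is \emph{alternating-free}.

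\medskip

\noindent \textbf{Definition.} (i) $G(r)$ is the least $n$ such that $\Gamma_{n,n}$ has no alternating-free coloring with $r$ colors.

\noindent (ii) $g(n)$ is the least number of colors in an alternating-free coloring of $\Gamma_{n,n}$.

\medskip

Thus $G(r) > n$ if and only if $g(n) \le r$. Shelah showed that $G(r) \le r^{\binom{r+1}{2}} + 1$. Indeed, among this many columns, two are colored identically on a given set of $r+1$ rows, and two of the $r+1$ row edges between these columns share a color. Lower order improvements were obtained by Gy\'arf\'as \cite{Gyarfas}, Corsten \cite{Corsten} and Mili\'cevi\'c \cite{Milicevic}.

In the other direction, Heinrich \cite{H90} and Faudree, Gy\'arf\'as and Sz\H{o}nyi \cite{FaGySz} gave constructions of polynomial size, showing that $G(r) = \Omega(r^3)$. Graham, Rothschild and Spencer \cite{GrRoSp} asked whether $G(r)$ is bounded by a polynomial. Conlon, Fox, Lee and Sudakov \cite{CFLS} showed that it is not, by proving that
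\[ G(r) > 2^{c (\log r)^{5/2}/\sqrt{\log \log r}} \]
for some $c>0$. To our knowledge, this is the best lower bound in the literature. Our main result replaces the polylogarithmic exponent by an almost linear one.

\begin{THM} \label{thm:main}
There is a constant $C$ such that, for all sufficiently large $r$,
\[ \log G(r) \ge r \cdot 2^{-C (\log r)^{2/3}}. \]
In particular, $G(r) \ge 2^{r^{1-o(1)}}$.
\end{THM}

Together with Shelah's bound, this places $\log G(r)$ between $r^{1-o(1)}$ and $r^{2+o(1)}$. We will prove it in the following form.

\begin{THM} \label{thm:colors}
For all sufficiently large integers $t$,
\[ g(2^t) \le t \cdot 2^{66 (\log t)^{2/3}}. \]
\end{THM}

To deduce Theorem~\ref{thm:main}, take $t = \lfloor r \cdot 2^{-66(\log r)^{2/3}} \rfloor$. For large $r$ we get $g(2^t) \le r$, and so $G(r) > 2^t$.

\subsection{An outline of the construction}

Let $n = 2^t$. The construction has two stages. In the first, we cut the grid into two pieces, cut each piece again, and so on, alternating between columns and rows and choosing a new random cut in every piece. This is a random protocol tree in the sense of communication complexity \cite{KuNi, Yao}. The pieces that meet two given rows form a critical branching process, so there are only $t^{O(1)}$ of them. Coloring each edge according to the piece in which it is cut already gives $g(2^t) \le t^4$.

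The second stage reduces the number of colors. Every edge receives a short \emph{signature} made of random hash values. For each pair of rows, the rectangles that the signatures fail to destroy are recorded in a graph on the columns, and similarly for each pair of columns. We then finish by properly coloring these graphs. The reduction to chromatic numbers, and the idea of assigning random values to edges according to the first bit in which two labels differ, both come from \cite[Section 3]{CFLS}. There, one partition of the pairs of columns serves all rows, and the reduction is applied in one direction. Here the partitions depend on both coordinates, and the rectangles are shared between the two directions.

Since there are about $2^{2t}$ pairs to handle, we must expect some pair to see about $t$ unlikely coincidences. The aim is to make each coincidence cost only $t^{o(1)}$ colors. The tree from the first stage is too deep for this. We therefore send each edge down a second tree, of depth $t^{o(1)}$, which searches for the level at which the edge was cut. At each step of the search an independent random test stops almost every edge.

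The rest of the paper is arranged as follows. Section~\ref{sec:prelim} contains two lemmas about random trees. The first stage is carried out in Section~\ref{sec:split} and the second in Section~\ref{sec:proof}, where we prove Theorem~\ref{thm:colors}. Section~\ref{sec:conclusion} contains an application to hypergraphs and some open questions.

\medskip

\noindent \textbf{Notation.} Logarithms are in base $2$ and $[m] = \{1, \dots, m\}$. From now on a \emph{word} is a finite binary string. We write $|w|$ for the length of a word $w$ and $w \wedge w'$ for the longest common prefix of $w$ and $w'$. The interval $[a,b)$ consists of the integers $i$ with $a \le i < b$. Constants have not been optimized.

\section{Preliminaries}
\label{sec:prelim}

The first lemma is a standard tail estimate for a critical Galton--Watson process.

\begin{LEMMA} \label{lem:branching}
Let $q$ be a positive integer. Let $W_0, \dots, W_m$ be random nonnegative integers such that $W_0 \le 1$ and, conditioned on $W_0, \dots, W_i$, the variable $W_{i+1}$ has distribution $\mathrm{Bin}(qW_i, 1/q)$. Then, for every $s \ge 0$,
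\[ \PP[W_m \ge (m+1)s] \le 2^{1-s}. \]
\end{LEMMA}

\begin{proof}
For every $j \ge 1$,
\[ \EE\left[ \Big(1 + \frac{1}{j+1}\Big)^{W_{i+1}} \,\Big|\, W_0, \dots, W_i \right] = \Big(1 + \frac{1}{q(j+1)}\Big)^{qW_i} \le e^{W_i/(j+1)} \le \Big(1 + \frac1j\Big)^{W_i}. \]
Applying this for $j = m, m-1, \dots, 1$ gives $\EE[(1 + \frac{1}{m+1})^{W_m}] \le \EE[2^{W_0}] \le 2$. Since $(1 + \frac{1}{m+1})^{m+1} \ge 2$, the lemma follows from Markov's inequality.
\end{proof}

By a \emph{binary tree} we mean a finite rooted tree in which each node has at most two children. Suppose that some nodes of such a tree $T$ are \emph{marked}. A \emph{marked antichain} is a set of nodes, none an ancestor of another, such that the last common ancestor of any two of them is marked. Let $\omega(T)$ be the largest size of a marked antichain. For uniformly random trees with random marks, this parameter has been studied as the clique number of a random cograph \cite{ABBDS, BDG}. We need a crude bound that holds for every tree and has an exponential tail.

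\begin{LEMMA} \label{lem:marks}
Let $A, H \ge 1$ and $J \ge 0$ be integers and let $U \ge 4AH$. Let $T_1, \dots, T_m$ be binary trees, each of height at most $H$ and with at most $A^J$ leaves. Suppose that all their nodes are marked independently, each with probability at most $U^{-2}$. Then, for every $s \ge 0$,
\[ \PP\Big[ \sum_{i=1}^m \omega(T_i) > 2^J (m \log U + s) \Big] \le 2^{-s}. \]
\end{LEMMA}

\begin{proof}
By independence and Markov's inequality, it is enough to show that a single such tree $T$ satisfies
\begin{equation} \label{eq:mgf}
\EE\big[ 2^{\omega(T)/2^J} \big] \le U.
\end{equation}
We use induction on $J$. If $J = 0$, then $T$ is a path and $\omega(T) = 1$, so \eqref{eq:mgf} holds.

Let $J \ge 1$ and $p = U^{-2}$. For a node $v$, let $T_v$ be the subtree rooted at $v$ and put $F_v = \EE[2^{\omega(T_v)/2^{J-1}}]$. If $v$ has one child $u$, then $F_v = F_u$. If $v$ has two children $u$ and $u'$, then $\omega(T_v)$ is the sum of $\omega(T_u)$ and $\omega(T_{u'})$ when $v$ is marked, and their maximum otherwise. Hence $F_v \le F_u + F_{u'} + pF_uF_{u'}$, that is,
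\begin{equation} \label{eq:submult}
1 + pF_v \le (1 + pF_u)(1 + pF_{u'}).
\end{equation}

Call $v$ \emph{big} if $T_v$ has more than $A^{J-1}$ leaves, and \emph{small} otherwise. By induction, $F_v \le U$ for every small $v$. There are at most $A$ big nodes at each depth and none at depth $H$, so the big nodes have at most $2AH$ small children in total. If the root $o$ is big, then applying \eqref{eq:submult} at the big nodes gives
\[ 1 + pF_o \le (1 + pU)^{2AH} \le (1 + 1/U)^{U/2} < 2. \]
So $F_o \le U^2$, and this also holds if $o$ is small. By Jensen's inequality, the left-hand side of \eqref{eq:mgf} is at most $\sqrt{F_o} \le U$.
\end{proof}

\section{Splitting the grid}
\label{sec:split}

The following lemma provides the first stage of the construction.

\begin{LEMMA} \label{lem:split}
Let $t$ be sufficiently large, $n = 2^t$ and $d = 8t$. There are sets $X_w \subseteq X$ and $Y_w \subseteq Y$, indexed by the words $w$ of length at most $d$, with $X_\emptyset = X$ and $Y_\emptyset = Y$, such that the following hold.
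\begin{enumerate}
\item[(a)] Let $|w| < d$. If $|w|$ is even, then $X_{w0} = X_{w1} = X_w$ and $Y_w$ is the disjoint union of $Y_{w0}$ and $Y_{w1}$. If $|w|$ is odd, the same holds with $X$ and $Y$ interchanged.
\item[(b)] If $|w| = d$, then $X_w \times Y_w$ contains no edge of $\Gamma_{n,n}$.
\item[(c)] Each pair of rows is contained in $X_w$ for at most $t^4$ words $w$, and each pair of columns is contained in $Y_w$ for at most $t^4$ words $w$.
\end{enumerate}
\end{LEMMA}

\begin{proof}
Make each of the splits in (a) by tossing an independent fair coin for every element of the set being split. Parts are allowed to be empty.

As long as the endpoints of a given edge lie in a common set $X_w \times Y_w$, every second split separates them with probability $1/2$. So the edge violates (b) with probability $2^{-4t}$. There are fewer than $2^{3t}$ edges, so (b) holds with probability $1 - o(1)$.

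For (c), fix a pair $e$ of rows and let $W_i$ be the number of words $w$ of length $2i$ with $e \subseteq X_w$. There are then exactly $2W_i$ such words of length $2i+1$, for $i<4t$. Independently, each of these has one such extension of length $2i+2$ with probability $1/2$, and none otherwise. For a pair of columns, we instead let $W_i$ count the words of length $2i+1$ whose set $Y_w$ contains the pair. In both cases Lemma~\ref{lem:branching} applies with $q = 2$, and gives $\PP[W_i \ge 3t(4t+1)] \le 2^{1-3t}$. There are fewer than $2^{2t}$ pairs and at most $4t+1$ values of $i$, so with probability $1-o(1)$ none of these events occurs. Each pair is then contained in $O(t^3)$ of the sets, which gives (c).
\end{proof}

Fix such a system of sets. By (a), each vertex $(x,y)$ lies in $X_w \times Y_w$ for exactly one word $w$ of length $d$, which we denote by $\Phi(x,y)$. More generally, $(x,y) \in X_w \times Y_w$ if and only if $w$ is a prefix of $\Phi(x,y)$. For an edge with endpoints $u$ and $v$, we call $\Phi(u) \wedge \Phi(v)$ its \emph{node} and the length of this word its \emph{time}. By (b), all times lie in $[0,d)$. By (a), row edges have even time and column edges have odd time.

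Consider a rectangle, and let $z$ be the longest common prefix of the words of its four corners. If $|z|$ is even, then the bit following $z$ depends only on the column. This gives the following fact.

\begin{enumerate}
\item[$(*)$] If $|z|$ is even, then both row edges have node $z$, while the nodes of the two column edges begin with $z0$ and $z1$, in some order. If $|z|$ is odd, the same holds with rows and columns interchanged.
\end{enumerate}

We can now prove a weak form of Theorem~\ref{thm:colors}. It will be used again, on a much smaller grid, in the next section.

\begin{PROP} \label{prop:weak}
For all sufficiently large $t$, $g(2^t) \le t^4$.
\end{PROP}

\begin{proof}
For each pair of rows $\{x,x'\}$, list the at most $t^4$ words $w$ with $x,x' \in X_w$. Color each column edge $(x,x';y)$ by the position of its node in this list. Color the row edges in the same way, using one list for each pair of columns. By $(*)$, every rectangle has two opposite edges with different nodes. They are colored from the same list, so their colors differ.
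\end{proof}

\section{Reducing the number of colors}
\label{sec:proof}

In this section we prove Theorem~\ref{thm:colors}. Let $t$ be sufficiently large, and keep $n$, $d$, $X_w$, $Y_w$ and $\Phi$ from Section~\ref{sec:split}. Put $k = \lceil (\log t)^{1/3} \rceil$, so that $2^{(k-1)^3} < t \le 2^{k^3}$, and let
\[ B = 2^{k^2}, \qquad L = k+1, \qquad D = BL, \qquad \ell = 12k^3, \qquad K_0 = 2^{4k}, \qquad K_1 = 2^{8k^2}. \]
Let $\Omega = \{0,1\}^\ell$ and $R = |\Omega| \ge t^{12}$. Using Proposition~\ref{prop:weak}, fix an alternating-free coloring $\gamma$, with at most $\ell^4$ colors, of the grid whose rows and columns are both indexed by $\Omega$.

\subsection{Routing the edges}

We search for the time of an edge by an unbalanced binary search. Given an interval $[a,b)$ with at least two elements, let $j \ge 0$ be the largest integer with $B^j < b-a$, and call $c = a + B^j$ the \emph{split point}. The \emph{early part} of the interval is $[a,c)$ and the \emph{late part} is $[c,b)$. Starting from $[0,d)$ and splitting down to singletons, we obtain a binary tree of $2d-1$ intervals.

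Define the rank of an interval $[a,b)$ to be $\lceil \log_B (b-a) \rceil$. The rank of $[0,d)$ is at most $L$, since $B^L \ge 8t$. Passing to the early part lowers the rank, and so does passing to the late part $B-1$ times in succession. Hence every descending path in the tree of intervals has at most $D$ steps, and at most $L$ of these go to an early part.

Next we define a larger rooted tree, whose nodes we call \emph{states}. Each state $\sigma$ carries an interval $I_\sigma = [a,b)$ and a word $w_\sigma$ of length $a$. The root carries $[0,d)$ and the empty word. If $I_\sigma$ is a singleton, then $\sigma$ is \emph{terminal} and has no children. Otherwise, let $c$ be the split point of $I_\sigma$. For each $\kappa, \lambda \in \Omega$, the state $\sigma$ has a separate \emph{family} $\pi = (\sigma, \kappa, \lambda)$ of children, consisting of
\begin{itemize}
\item one \emph{early child}, with interval $[a,c)$ and word $w_\sigma$;
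\item for each word $w$ of length $c$ that begins with $w_\sigma$, one \emph{late child}, with interval $[c,b)$ and word $w$.
\end{itemize}
Note that many different states carry the same interval and word.

We now choose the following functions independently and uniformly at random.
\begin{itemize}
\item For each nonterminal state $\sigma$, a function $\phi_\sigma \colon X \cup Y \to \Omega$ and, for each word $z$ with $|z| < \ell$, a function $h_{\sigma,z} \colon X \cup Y \to [K_1]$.
\item For each family $\pi$, a function $\rho_\pi$ that assigns a \emph{label} in $\{0,1\}^{3\ell}$ to the word of each late child in $\pi$ and, for each word $z$ with $|z| < 3\ell$, a function $h_{\pi,z} \colon X \cup Y \to [K_0]$.
\end{itemize}

Every edge of the grid travels down the tree of states, starting at the root. Suppose it has reached $\sigma$. It \emph{stops} there if $\sigma$ is terminal, or if the map $(x,y) \mapsto (\phi_\sigma(x), \phi_\sigma(y))$ takes different values at its two endpoints. Otherwise, let $(\kappa, \lambda)$ be the common value and $c$ the split point of $I_\sigma$. The edge moves to a child in the family $(\sigma, \kappa, \lambda)$. If its time is less than $c$, this is the early child. If not, it is the late child whose word consists of the first $c$ bits of the node of the edge.

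By induction, if an edge visits $\sigma$, then its time lies in $I_\sigma$ and its node begins with $w_\sigma$.

\subsection{The coloring}

The \emph{signature} of a row edge $(x;y,y')$ has two parts.
\begin{enumerate}
\item[(1)] The first part has one entry for each move that the edge makes to an early child. Suppose the move is into the family $\pi$, with split point $c$, and let $w$ and $w'$ be the prefixes of length $c$ of $\Phi(x,y)$ and $\Phi(x,y')$. If $\rho_\pi(w) \ne \rho_\pi(w')$, the entry is $h_{\pi,z}(x)$, where $z = \rho_\pi(w) \wedge \rho_\pi(w')$. Otherwise it is $1$. The entries are listed in the order of the moves, and the list is padded with ones to length $L$.
\item[(2)] Suppose the edge stops at a nonterminal state $\sigma$, so that $\phi_\sigma(y) \ne \phi_\sigma(y')$. The second part consists of $h_{\sigma,z}(x)$, where $z = \phi_\sigma(y) \wedge \phi_\sigma(y')$, and the color under $\gamma$ of the edge $(\phi_\sigma(x); \phi_\sigma(y), \phi_\sigma(y'))$. If the edge stops at a terminal state, the second part is $(1,1)$.
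\end{enumerate}
Signatures of column edges are defined by interchanging rows and columns. All signatures lie in $[K_0]^L \times [K_1] \times [\ell^4]$, a set of size at most $2^{13k^2}$.

We now define the graphs that account for the remaining rectangles. Fix a pair of rows $e = \{x,x'\}$, and say that a function $h$ \emph{collides} if $h(x) = h(x')$. Let $\sigma$ be a nonterminal state with $\phi_\sigma(x) = \phi_\sigma(x') = \kappa$. Define a graph $\cC_\sigma$ whose vertices are the children of $\sigma$ in the families $(\sigma, \kappa, \lambda)$, $\lambda \in \Omega$. Two distinct children are adjacent if one of the following holds.
\begin{enumerate}
\item[(i)] They lie in families $(\sigma, \kappa, \lambda)$ and $(\sigma, \kappa, \lambda')$ with $\lambda \ne \lambda'$, and $h_{\sigma, \lambda \wedge \lambda'}$ collides.
\item[(ii)] They lie in the same family, and one of them is early.
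\item[(iii)] They are late children in the same family $\pi$, with words $w$ and $w'$, and either $\rho_\pi(w) = \rho_\pi(w')$ or $h_{\pi, \rho_\pi(w) \wedge \rho_\pi(w')}$ collides.
\end{enumerate}
Write $(e;y)$ for the column edge $(x,x';y)$. Let $\cG_e$ be the graph on $Y$ in which $y$ and $y'$ are adjacent if $(e;y)$ and $(e;y')$ both visit some state $\sigma$ and then move to distinct children that are adjacent in $\cC_\sigma$. For a pair of columns $e$, we define a graph $\cG_e$ on $X$ in the same way.

\begin{LEMMA} \label{lem:valid}
If $\chi(\cG_e) \le s$ for every pair of rows $e$ and every pair of columns $e$, then $g(n) \le 2^{13k^2} s$.
\end{LEMMA}

\begin{proof}
Fix a proper coloring of each $\cG_e$ with colors from $[s]$. Color the column edge $(x,x';y)$ by its signature together with the color of $y$ in $\cG_{\{x,x'\}}$. Color the row edge $(x;y,y')$ by its signature together with the color of $x$ in $\cG_{\{y,y'\}}$.

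Consider a rectangle with rows $x,x'$ and columns $y,y'$ in which opposite edges have equal signatures. It suffices to show that $y$ and $y'$ are adjacent in $\cG_{\{x,x'\}}$, or that $x$ and $x'$ are adjacent in $\cG_{\{y,y'\}}$. Let $\sigma$ be the last state visited by all four edges. Their times all lie in $I_\sigma$ and include both parities, so $\sigma$ is not terminal.

\medskip

\noindent \textbf{Case 1}: $\phi_\sigma(x) \ne \phi_\sigma(x')$ and $\phi_\sigma(y) \ne \phi_\sigma(y')$.

All four edges stop at $\sigma$. Their signatures contain the colors under $\gamma$ of the four corresponding edges of a rectangle in $\Omega \times \Omega$. Since $\gamma$ is alternating-free, this case cannot occur.

\medskip

\noindent \textbf{Case 2}: Exactly one of the equalities $\phi_\sigma(x) = \phi_\sigma(x')$ and $\phi_\sigma(y) = \phi_\sigma(y')$ holds.

By symmetry, suppose that $\phi_\sigma(x) = \phi_\sigma(x') = \kappa$ and that $\lambda = \phi_\sigma(y)$ differs from $\lambda' = \phi_\sigma(y')$. Both row edges stop at $\sigma$. As their signatures agree, $h_{\sigma, \lambda \wedge \lambda'}(x) = h_{\sigma, \lambda \wedge \lambda'}(x')$. The column edges move into the families $(\sigma, \kappa, \lambda)$ and $(\sigma, \kappa, \lambda')$, so $y$ and $y'$ are adjacent by (i).

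\medskip

\noindent \textbf{Case 3}: $\phi_\sigma(x) = \phi_\sigma(x')$ and $\phi_\sigma(y) = \phi_\sigma(y')$.

All four edges move into one family $\pi$, but not all to the same child. Let $c$ be the split point of $I_\sigma$ and let $z$ be as in $(*)$. We have $|z| < c$, for otherwise all four edges would move to the same late child. By symmetry, suppose that $|z|$ is even. Then both row edges have time $|z|$ and move to the early child. So at most one column edge moves to the early child. If one does, then $y$ and $y'$ are adjacent by (ii).

Suppose instead that the column edges in columns $y$ and $y'$ move to late children, with words $w$ and $w'$ respectively. By $(*)$, $w \ne w'$. Moreover, $w$ is the prefix of length $c$ of both $\Phi(x,y)$ and $\Phi(x',y)$, and $w'$ is that of both $\Phi(x,y')$ and $\Phi(x',y')$. If $\rho_\pi(w) \ne \rho_\pi(w')$, put $z' = \rho_\pi(w) \wedge \rho_\pi(w')$. The two row edges then record $h_{\pi,z'}(x)$ and $h_{\pi,z'}(x')$ for this move. They have followed the same route so far, so these entries occupy the same position in their signatures and are equal. Whether or not the two labels differ, $y$ and $y'$ are therefore adjacent by (iii).
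\end{proof}

The next lemma allows us to work with cliques. Recall that a \emph{cograph} is a graph that can be built from single vertices by disjoint unions and joins. Cographs are closed under taking induced subgraphs and under substituting cographs for vertices.

\begin{LEMMA} \label{lem:cograph}
The chromatic number of $\cG_e$ equals the size of its largest clique.
\end{LEMMA}

\begin{proof}
Both parameters take the maximum under disjoint unions and add under joins, so it suffices to show that $\cG_e$ is a cograph. By symmetry, let $e$ be a pair of rows.

We first check that each $\cC_\sigma$ is a cograph. Within a family $\pi$, the late children with a given label form a clique. For $|z| < 3\ell$, the graph on the late children whose labels begin with $z$ is the join or the disjoint union of the graphs for $z0$ and $z1$, according to whether $h_{\pi,z}$ collides. The early child is joined to all the late children. The families are then assembled in the same way, using the prefixes of $\lambda$ and the functions $h_{\sigma,z}$.

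Now consider the subgraph of $\cG_e$ induced on the columns $y$ for which $(e;y)$ visits a given state $\sigma$. Either all of these edges stop at $\sigma$ or none does. In the first case the subgraph has no edges. In the second it is obtained from an induced subgraph of $\cC_\sigma$ by substituting the corresponding subgraphs for the children. The lemma follows by induction, working up to the root.
\end{proof}

It remains to bound the cliques.

\begin{LEMMA} \label{lem:cliques}
Let $e$ be a fixed pair of rows or of columns. With probability at least $1 - t^6 2^{-3t}$, every clique in $\cG_e$ has at most $t \cdot 2^{52k^2}$ vertices.
\end{LEMMA}

We prove this in the next subsection. Assuming it for now, we finish the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{thm:colors}]
There are fewer than $2^{2t}$ pairs $e$, so for some choice of the random functions the conclusion of Lemma~\ref{lem:cliques} holds for all of them. Lemmas~\ref{lem:valid} and~\ref{lem:cograph} then give $g(2^t) \le t \cdot 2^{65k^2}$. Finally, $65k^2 \le 66(\log t)^{2/3}$ for large $t$.
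\end{proof}

\subsection{Proof of Lemma~\ref{lem:cliques}}

By symmetry, let $e = \{x,x'\}$ be a pair of rows. Put $N = t^4$ and $M = t^7$.

We define \emph{available} and \emph{open} states recursively. The root is available. An available state $\sigma$ is open if it is not terminal and $\phi_\sigma(x) = \phi_\sigma(x')$. A child $\sigma'$ of an open state $\sigma$ is available if it is a vertex of $\cC_\sigma$ and $e \subseteq X_{w_{\sigma'}}$. These notions depend only on the functions $\phi_\sigma$. Each edge $(e;y)$ visits only available states, and it stops at the first one that is not open. The members of a family have distinct words, so by Lemma~\ref{lem:split}(c) each family has at most $N$ available members.

Fix an ordering of all states in which parents come before their children. Call an open state \emph{extra} if some member of its family that precedes it is also open.

\begin{CLAIM} \label{claim:open}
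With probability at least $1 - 33t^5 2^{-3t}$, there are at most $M$ open states and fewer than $3t$ extra states.
\end{CLAIM}

\begin{proof}
Call $(I_\sigma, w_\sigma)$ the \emph{type} of $\sigma$. An open state has a type $(I,w)$ with $|I| \ge 2$ and $e \subseteq X_w$, and there are at most $2dN = 16t^5$ such types. Fix one of them. The type of a state determines the type of its parent, so there is a unique chain of $m+1 \le D$ types leading from the type of the root to $(I,w)$. Number these from $0$ to $m$ and let $W_i$ be the number of open states of the $i$-th type. For $i<m$, each such state has exactly $R$ available children of the next type, one for each $\lambda \in \Omega$. Each of these is open independently with probability $1/R$. By Lemma~\ref{lem:branching} with $q = R$, we have $\PP[W_m \ge 3tD] \le 2^{1-3t}$. So, except with probability at most $32t^5 2^{-3t}$, the number of open states is at most $48t^6 D \le M$.

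For the second assertion, reveal the functions $\phi_\sigma$ one at a time in the fixed order. Call an available state \emph{suspect} if some member of its family that precedes it is open. We know whether $\sigma$ is suspect before revealing $\phi_\sigma$, and it is then open with conditional probability at most $1/R$. Hence the probability that at least $3t$ of the first $MN$ suspect states are open is at most
\[ \binom{MN}{3t} R^{-3t} \le (MN/R)^{3t} \le 2^{-3t}. \]
If there are at most $M$ open states, then there are at most $MN$ suspect states. Since the extra states are exactly the open suspect states, the claim follows.
\end{proof}

From now on, fix functions $\phi_\sigma$ for which the conclusion of Claim~\ref{claim:open} holds. All remaining probabilities refer to the labels and the hash functions. We may assume that the root is open, since otherwise $\cG_e$ has no edges.

Call an available late child \emph{repeated} if its label equals that of an available late child that precedes it in the same family.

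\begin{CLAIM} \label{claim:repeat}
With probability at least $1 - 2^{-3t}$, there are fewer than $3t$ repeated children.
\end{CLAIM}

\begin{proof}
There are at most $MRN$ available late children. If we reveal their labels in order, each is repeated with conditional probability at most $N/R^3$. So at least $3t$ are repeated with probability at most $(MN^2/R^2)^{3t} \le 2^{-3t}$.
\end{proof}

We will apply Lemma~\ref{lem:marks} twice. The first application controls how many open states a clique can use. The open states form a rooted tree. Cut this tree between each extra state and its parent. This leaves $m \le 3t$ components, and within a component the children of any state lie in distinct families.

Turn the components into binary trees $T_1, \dots, T_m$ as follows. Suppose that $\sigma$ has children in its component, lying in the families $(\sigma, \kappa, \lambda)$ for $\lambda \in \Lambda$. Replace the links from $\sigma$ to these children by the binary tree of all prefixes of words in $\Lambda$. Here the empty prefix is identified with $\sigma$, and each $\lambda \in \Lambda$ with the corresponding child. For $|z| < \ell$, mark the prefix $z$ in this tree if $h_{\sigma,z}$ collides. Leave the leaves of $T_1, \dots, T_m$ unmarked.

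\begin{CLAIM} \label{claim:global}
With probability at least $1 - 2^{-3t}$, we have $\sum_{i=1}^m \omega(T_i) \le t \cdot 2^{8k}$.
\end{CLAIM}

\begin{proof}
Each $T_i$ has height at most $D\ell \le 2^{2k^2}$ and has at most $M \le 2^{7k^3}$ leaves. The marks are independent and have probability at most $1/K_1 = 2^{-8k^2}$. Apply Lemma~\ref{lem:marks} with $A = 2^{k^2}$, $H = 2^{2k^2}$, $J = 7k$, $U = 2^{4k^2}$ and $s = 3t$. The resulting bound is at most $2^{7k}(12k^2 t + 3t) \le t \cdot 2^{8k}$.
\end{proof}

The second application controls the contribution of each open state. For an open state $\sigma$ with $\phi_\sigma(x) = \kappa$, let $T^\sigma$ be the complete binary tree of words of length at most $4\ell$. Mark a word $z$ with $|z| < \ell$ if $h_{\sigma,z}$ collides. For $\lambda \in \Omega$ and $|z| < 3\ell$, mark the concatenation $\lambda z$ if $h_{\pi,z}$ collides, where $\pi = (\sigma, \kappa, \lambda)$. Leave the leaves unmarked. Put $s_0 = t \cdot 2^{2k^2}$.

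\begin{CLAIM} \label{claim:local}
With probability at least $1 - 2^{-3t}$, every set $S$ of at most $s_0$ open states satisfies $\sum_{\sigma \in S} \omega(T^\sigma) \le t \cdot 2^{51k^2}$.
\end{CLAIM}

\begin{proof}
The marks in all the trees $T^\sigma$ are independent and have probability at most $1/K_0 = 2^{-4k}$. Each tree has height $48k^3$ and has $2^{48k^3}$ leaves. For a fixed set $S$, apply Lemma~\ref{lem:marks} with $A = 2^k$, $H = 48k^3$, $J = 48k^2$, $U = 2^{2k}$ and $s = 8k^3 s_0 + 3t$. Except with probability at most $2^{-8k^3 s_0 - 3t}$, the sum is at most
\[ 2^{48k^2}\big(2ks_0 + 8k^3 s_0 + 3t\big) \le t \cdot 2^{51k^2}. \]
There are at most $(M+1)^{s_0} \le 2^{8k^3 s_0}$ choices of $S$, so the claim follows from the union bound.
\end{proof}

The conclusions of all four claims hold simultaneously with probability at least $1 - t^6 2^{-3t}$. Assume that they do, and let $Q$ be a clique in $\cG_e$. For $y \in Q$, let $\sigma(y)$ be the last open state visited by $(e;y)$, and put $S = \{\sigma(y) : y \in Q\}$.

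We first show that $|S| \le s_0$. Let $S^*$ be the set of states in $S$ with no proper descendant in $S$. Every state in $S$ lies on the path from the root to a member of $S^*$. Such a path contains at most $D$ states, so $|S| \le D|S^*|$.

Suppose that two distinct members $\sigma(y)$ and $\sigma(y')$ of $S^*$ lie in the same component. Neither is an ancestor of the other, so the routes of $(e;y)$ and $(e;y')$ part at their last common ancestor $\sigma$. The state $\sigma$ and the two children to which the edges move also lie in this component. These children therefore belong to distinct families $(\sigma, \kappa, \lambda)$ and $(\sigma, \kappa, \lambda')$. Since $y$ and $y'$ are adjacent in $\cG_e$, condition (i) holds and $h_{\sigma, \lambda \wedge \lambda'}$ collides. In other words, the last common ancestor of $\sigma(y)$ and $\sigma(y')$ in the corresponding tree $T_i$ is marked. Thus $S^*$ meets each $T_i$ in a marked antichain, and Claim~\ref{claim:global} gives
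\[ |S| \le D \cdot t \cdot 2^{8k} \le s_0. \]

Now fix $\sigma \in S$ and consider the columns $y \in Q$ with $\sigma(y) = \sigma$. Their edges $(e;y)$ move to available children of $\sigma$ and stop there. Since these columns are pairwise adjacent, the children are distinct and form a clique in $\cC_\sigma$. To an early child in this clique, lying in the family $(\sigma, \kappa, \lambda)$, assign the node $\lambda$ of $T^\sigma$. By (i), these nodes form a marked antichain, so there are at most $\omega(T^\sigma)$ early children in the clique. To a late child in the clique that is not repeated, with family $\pi = (\sigma, \kappa, \lambda)$ and word $w$, assign the leaf $\lambda \rho_\pi(w)$ of $T^\sigma$. These leaves are distinct, and by (i) and (iii) they form a marked antichain. So there are at most $\omega(T^\sigma)$ such children as well. All other children in the clique are repeated.

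Summing over $\sigma \in S$ and using Claims~\ref{claim:repeat} and~\ref{claim:local}, we obtain
\[ |Q| \le 2 \sum_{\sigma \in S} \omega(T^\sigma) + 3t \le t \cdot 2^{52k^2}. \]
This proves Lemma~\ref{lem:cliques}. \qed

\section{Concluding Remarks}
\label{sec:conclusion}

\subsection{The Erd\H{o}s--Gy\'arf\'as problem in hypergraphs}

Let $f_3(n,4,3)$ be the least number of colors needed to color the triples of an $n$-element set so that every four elements span at least three colors. Conlon, Fox, Lee and Sudakov \cite[Proposition 4.1]{CFLS} proved that $f_3(2n,4,3) \le 2\lceil \log n \rceil^2 g(n)$ for $n \ge 2$. From this they deduced that $f_3(n,4,3) \le 2^{O((\log n)^{2/5} (\log \log n)^{1/5})}$. Using Theorem~\ref{thm:colors} in their inequality gives a polylogarithmic bound.

\begin{COR}
$f_3(n,4,3) \le (\log n)^{3+o(1)}$.
\end{COR}

\subsection{The growth of $G(r)$}

Theorem~\ref{thm:main} falls just short of an exponential bound. The loss comes from balancing three factors: the number $K_0^L$ of lists in the first part of a signature, the depth $D \approx t^{1/L}$ of the search, and the factor $t^{O(1/\log K_0)}$ from Lemma~\ref{lem:marks}. We do not see how to remove it.

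\begin{QUES}
Is there a constant $c > 0$ such that $G(r) \ge 2^{cr}$ for all $r$?
\end{QUES}

More importantly, we have not determined the power of $r$ in $\log G(r)$, which is now known to lie between $1$ and $2$. In our construction, a clique of size $s$ in $\cG_e$ can be created by about $s$ independent coincidences, and so the method seems unable to go beyond the exponent $1$. By contrast, when one side of the grid has only $cr^2$ vertices, the other may have $r^{(1/2 - o(1))r^2}$ \cite[Theorem 1.3(iii)]{CFLS}. An upper bound matching Theorem~\ref{thm:main} would therefore have to use many more rows than Shelah's argument does.

\begin{QUES}
Is $G(r) = 2^{r^{1+o(1)}}$?
\end{QUES}

\end{document}
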